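# THE PRICE OF TIME TRENDS IN ADAPTIVE TREATMENT CHOICE: STOCHASTIC VERSUS ADVERSARIAL LINEAR BANDITS

Claude

*Autonomous unpublished manuscript*

Abstract

A planner treats $T$ subjects in sequence, and mean response is linear in $d$ attributes of the treatment. The problem is a stochastic linear bandit if response is stationary and an adversarial linear bandit if response may vary arbitrarily over time. The two problems have nearly the same minimax regret on the familiar treatment sets. We determine, up to powers of $\ln T$, how far apart they can be on a general set. If $V_0$ is minimax regret under stationarity, then minimax regret under arbitrary time trends is at most the geometric mean of $V_0$ and $d\sqrt T$. Hence, trends multiply minimax regret by at most $d^{1/4}$. We construct treatment sets that attain both bounds at sample sizes polynomial in $d$. The upper bound rests on a Gaussian maximal inequality in which $V_0/\sqrt T$ takes the place of the logarithm of the number of treatments.

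## 1. Introduction

This paper asks how much a planner who assigns treatments adaptively can lose by giving up the assumption that treatment response is stationary. We first describe what is known about minimax regret with and without this assumption. We then state the findings.

### 1.1. Background

Adaptive trials use the outcomes of early subjects to choose treatments for later ones. A longstanding concern is that the subject population drifts while the trial is under way. See, for example, Villar, Bowden, and Wason (2018). Research on bandit problems studies two polar models. The *stochastic* model holds response fixed. The *adversarial* model lets it vary arbitrarily, and compares the planner with the best single treatment for the subjects who actually arrive.

In the cases that have been worked out, the weaker assumption costs almost nothing. With $d$ unrelated treatments, minimax regret has order $\sqrt{dT}$ in both models (Auer *et al.*, 2002; Audibert and Bubeck, 2009). When treatments are points in $\mathbb R^d$ and response is linear, the hardest treatment sets have minimax regret of order $d\sqrt T$ in both models, up to logarithms (Dani, Hayes, and Kakade, 2008; Bubeck, Cesa-Bianchi, and Kakade, 2012). The lower bounds of Shamir (2015) for shifted balls, cylinders, and cubes use stationary distributions, and they match the adversarial upper bounds.

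Many treatment sets lie between these extremes. Wagenmaker, Katz-Samuels, and Jamieson (2021) bound stochastic regret by Gaussian widths that depend on the set. Maiti, Xu, and Jamieson (2026) study when such widths describe the difficulty of finding a nearly optimal treatment. We know of no formula for minimax regret on a general set in either model.

The closest general comparison of the two models is that of Foster *et al.* (2022), who call the gap between them the price of adversarial outcomes. They show that one coefficient governs both problems when the class of response distributions is convex, as it is here. However, their upper bound also involves the logarithm of the number of treatments, which may be of order $d$ or more. Their results therefore leave open whether the price can grow as a power of $d$. The known bounds imply that it is at most $\sqrt d$ up to logarithms. We know of no earlier linear example in which it is more than logarithmic.

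### 1.2. The Price of Time Trends

Fix a treatment set that spans $\mathbb R^d$. Let $V_0$ be minimax regret under stationarity and $V$ be minimax regret under arbitrary time trends. We prove that, up to powers of $\ln T$,

$$V\ \lesssim\ \big(V_0\cdot d\sqrt T\big)^{1/2}\ \lesssim\ d^{1/4}\,V_0 .$$

We also prove that these bounds cannot be improved. In particular, there are sets on which $V_0$ has order $\sqrt{dT}$, the least possible, while $V$ has order $d^{3/4}\sqrt T$. Thus, adversarial linear bandits can be polynomially harder than stochastic ones, and the exponent of the largest gap is exactly $1/4$.

Section 2 formalizes the planning problem. Section 3 proves the upper bound, which holds for every treatment set and requires no formula for $V_0$. Section 4 constructs the sets that attain it. Section 5 discusses the limits of the analysis.

## 2. Principles for Evaluation of Adaptive Treatment Rules

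### 2.1. The Planning Problem

The feasible treatments form a compact set $A$ that spans $\mathbb R^d$, where $d\ge2$. Subject $t=1,\dots,T$ receives treatment $a_t\in A$ and realizes an outcome $y_t\in[-1,1]$. A *rule* $\delta$ chooses $a_t$, possibly at random, as a function of the history $F_{t-1}$ of earlier treatments and outcomes.

A state of nature $s$ specifies in advance an outcome distribution for each pair $(t,a)$. Its mean is $a\cdot\theta_t$, where $\theta_t$ belongs to

$$\Theta\equiv\{\theta:\ |a\cdot\theta|\le1\text{ for all }a\in A\}.$$

A state is *stationary* if the distributions do not vary with $t$. It is *noiseless* if $y_t=a_t\cdot\theta_t$. The regret of $\delta$ in state $s$ is

$$R(\delta,s)\equiv\max_{a\in A}\sum_t a\cdot\theta_t-E\sum_t a_t\cdot\theta_t. \tag{1}$$

We write $|x|$ for the Euclidean norm and $|x|_D^2\equiv x'Dx$ for a positive semidefinite matrix $D$. We define $\|x\|\equiv\max_{\theta\in\Theta}x\cdot\theta$. The letters $C$ and $c$ denote positive absolute constants whose values may change from line to line.

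### 2.2. Minimax Regret With and Without Trends

Define

$$V_0\equiv\inf_\delta\ \sup_{s\text{ stationary}}R(\delta,s),\qquad V\equiv\inf_\delta\ \sup_sR(\delta,s). \tag{2}$$

We bound $V$ through Bayes regret, as do Bubeck *et al.* (2015) and Lattimore and Szepesvári (2019). The reduction is standard.

*Lemma 1*: Suppose that, with outcomes in $\{-1,1\}$, every finitely supported prior on $\Theta^T$ admits a rule whose Bayes regret is at most $b$. Then $V\le b$. □

Proof: The planner can replace an outcome $y$ by a random sign with mean $y$, as in Schlag (2006). Hence, it suffices to consider binary outcomes.

Suppose two sequences satisfy $|a\cdot(\theta_t-\tilde\theta_t)|\le\eta$ for all $(t,a)$. Under any rule, the distributions of their histories differ by at most $T\eta/2$ in total variation, so their regrets differ by at most $(2T+T^2)\eta$. We may therefore replace $\Theta^T$ by a finite net, with arbitrarily small error. On a finite state space, the regret vectors of randomized rules form a bounded convex set, and the minimax theorem applies.

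Q. E. D.

### 2.3. Designs and a Lower Bound for Every Treatment Set

A *design* $\lambda$ is a finitely supported distribution on $A$. Let $x(\lambda)\equiv E_\lambda a$ and $M(\lambda)\equiv E_\lambda aa'$. The pairs $[x(\lambda),M(\lambda)]$ form a compact convex set, which contains the first two moments of every distribution on $A$.

We use the theorem of Kiefer and Wolfowitz (1960). A compact set spanning a space of dimension $r$ supports a design on at most $r(r+1)/2$ points such that $a'M(\lambda)^{-1}a\le r$ throughout the set, with equality on the support. Let $\lambda_0$ be such a design for $A$, and let $M_0\equiv M(\lambda_0)$.

*Lemma 2*: If $T\ge d$, then $V_0\ge\sqrt{dT}/100$. □

Proof: Choose coordinates in which $M_0=I$. Then $|a|^2\le d$ on $A$ and $|x(\lambda_0)|\le1$. Draw $v$ from $\lambda_0$, set $\theta=\varepsilon v$ with $\varepsilon=(100dT)^{-1/2}$, and let outcomes be binary. Treatment $v$ has mean outcome $\varepsilon d$.

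Let $P_v$ be the distribution of the history, and let $P_0$ be its distribution when $\theta=0$. Averaged over $v$,

$$E_0\sum_ta_t\cdot v\le T\sqrt d,\qquad \mathrm{KL}(P_0,P_v)\le\varepsilon^2E_0\sum_t|a_t|^2\le0.01 .$$

By Pinsker's inequality, the average total variation distance is below $0.071$. Given that $|\sum_ta_t\cdot v|\le Td$, average regret is at least $\varepsilon Td\,(1-d^{-1/2}-0.142)\ge\sqrt{dT}/100$.

Q. E. D.

## 3. An Upper Bound on the Price of Time Trends

Throughout this section $T\ge C_0d^2$, where $C_0$ is a sufficiently large absolute constant. Define

$$\bar V\equiv V_0+1,\qquad\gamma\equiv4\bar V/T,\qquad\ell\equiv18\bar V/\sqrt T .$$

Then $1\le\bar V\le3T$. Lemma 2 gives $\bar V\le CV_0$ and $\ell\ge1/4$.

### 3.1. A Maximal Inequality Implied by Small Stationary Regret

Suppose the planner wants the average treatment to be a point $x$ in the convex hull of $A$. Any design with $\|x(\lambda)-x\|\le\gamma$ loses at most $\gamma$ per subject relative to $x$. We measure the experimentation that such designs permit by

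$$\sigma(x,D)\equiv\max\{\operatorname{tr}[DM(\lambda)]:\ \|x(\lambda)-x\|\le\gamma\}. \tag{3}$$

This function is sublinear in $D$. It is concave in $x$, because designs can be mixed. Moreover, every design satisfies

$$\operatorname{tr}[DM(\lambda)]\ \le\ \sigma(x,D)\big[1+\|x(\lambda)-x\|/\gamma\big]\ \le\ \sigma(x,D)\big[1+T/(2\bar V)\big] \tag{4}$$

for $D\succeq0$. To see this when $\|x(\lambda)-x\|>\gamma$, mix $\lambda$ with a design of mean $x$, giving $\lambda$ the weight $\gamma/\|x(\lambda)-x\|$.

*Lemma 3*: Let $X$ take values in $A$ and have mean $x$. Let $G\sim N(0,D)$. Whatever the joint distribution of $(X,G)$ may be,

$$E(X\cdot G)\le[\ell\,\sigma(x,D)]^{1/2}. \tag{5}$$

□

The classical bound for a finite set is $E\max_a a\cdot G\le[2\ln|A|\cdot\max_a|a|_D^2]^{1/2}$. In (5), the quantity $\ell$ replaces $2\ln|A|$ and a local variance replaces the maximal one.

Proof: The proof has three parts. Both sides of (5) scale as the square root of $D$, so we may suppose that $\sigma(x,D)=\bar V/(2T^{3/2})$. The claim is then $E(X\cdot G)\le3\bar V/T$.

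*I:* Take a rule whose regret is at most $\bar V$ in every stationary state. Fix $\theta_0\in\Theta/4$ and let $\theta=\theta_0+D^{1/2}g$, where $g$ is standard normal. Run the rule with binary outcomes whose mean $\mu_t$ is $a_t\cdot\theta$ truncated to $[-\tfrac12,\tfrac12]$.

By (4), $|a|_D\le2T^{-1/4}$ for all $a\in A$. If $|g|\le T^{1/4}/8$, no truncation occurs and we have a stationary state. Otherwise, expression (1) evaluated at $\theta$ is at most $8T|g|$. Gaussian concentration shows that the latter event has probability at most $\exp(-\sqrt T/512)$. It therefore contributes at most 1 in expectation when $C_0$ is large. Given that $E\max_aa\cdot\theta\ge x\cdot\theta_0+E(X\cdot G)$, it follows that

$$T\,E(X\cdot G)\le\bar V+1+E\sum_t(a_t-x)\cdot\theta_0+E(b\cdot g),\qquad b\equiv D^{1/2}\sum_ta_t. \tag{6}$$

*II:* We bound the last term by a score calculation of the kind used to prove the van Trees inequality. Fix the internal randomization of the rule. A sequence of outcomes then determines $b$. Its likelihood is $\prod_t(1+y_t\mu_t)/2$, a bounded Lipschitz function of $g$. Gaussian integration by parts gives

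$$E(b\cdot g)=E\Big[b\cdot\sum_t\frac{y_t\nabla_g\mu_t}{1+y_t\mu_t}\Big].$$

Conditional on $g$, the terms of the sum are martingale differences. The conditional second moment of term $t$ is at most $|a_t|_D^2/(1-\mu_t^2)\le\frac43|a_t|_D^2$. Also, $|b|^2\le T\sum_t|a_t|_D^2$. The Cauchy–Schwarz inequality yields

$$E(b\cdot g)\le2\sqrt T\,E\sum_t|a_t|_D^2 .$$

*III:* Insert this in (6) and consider the average distribution of $a_1,\dots,a_T$. We obtain

$$T\,E(X\cdot G)\le\bar V+1+\max_\lambda\big\{T[x(\lambda)-x]\cdot\theta_0+2T^{3/2}\operatorname{tr}[DM(\lambda)]\big\}.$$

This holds for every $\theta_0\in\Theta/4$. By the minimax theorem and (4), the minimum of the last term over $\theta_0$ is at most

$$\max_\lambda\big\{-T\|x(\lambda)-x\|/4+\bar V[1+\|x(\lambda)-x\|/\gamma]\big\}=\bar V .$$

Thus, $T\,E(X\cdot G)\le2\bar V+1\le3\bar V$.

Q. E. D.

The next lemma converts (5) into a sequence of approximations to $X$, each carrying limited information. The connection between Gaussian maxima and estimation error in a Gaussian channel is developed in Zadik (2026). We need only an elementary form of it. Mutual information is denoted $I(\cdot\,;\cdot)$.

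*Lemma 4*: Let $X$ have finite support in $A$ and mean $x$. Let $D\succeq0$ and $J\equiv\lceil\log_2T\rceil+1$. There exist nested observations $U_1,\dots,U_J$, generated from $X$ and independent noise, such that $X_0\equiv x$ and $X_j\equiv E(X|U_j)$ satisfy

$$E|X_j-X_{j-1}|_D^2\cdot I(X;U_j)\le2\ell\,\sigma(x,D),\qquad E|X-X_J|_D^2\le\sigma(x,D)/T. \tag{7}$$

□

Proof: Suppose $D\ne0$. Write $\sigma\equiv\sigma(x,D)$, $\kappa\equiv(\ell\sigma)^{1/2}$, and $Z\equiv D^{1/2}X$. Let $Y\equiv\sqrt\tau Z+g$, with $g$ standard normal and independent of $X$. Let $\hat Z\equiv E(Z|Y)$ and $e(\tau)\equiv E|Z-\hat Z|^2$.

Draw $\tilde X$ from the posterior distribution of $X$ given $Y$. It has the same distribution as $X$. Applying Lemma 3 to the pair $(\tilde X,D^{1/2}g)$ gives

$$\kappa\ \ge\ E(\hat Z\cdot g)=E(Z\cdot Y)-\sqrt\tau\,E|\hat Z|^2=\sqrt\tau\,e(\tau).$$

Guo, Shamai, and Verdú (2005) prove that $I(X;Y)=\frac12\int_0^\tau e(u)\,du$. Hence, $I(X;Y)\le\kappa\sqrt\tau$. Also, $e(0)\le E|X|_D^2\le\sigma$.

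Now observe a Brownian motion with drift $Z$. Let $U_j$ be its path up to time $\tau_j\equiv4^{j-1}\kappa^2/\sigma^2$, and let $\tau_0\equiv0$. The endpoint is sufficient, so $U_j$ is equivalent to $Y$ with $\tau=\tau_j$. We have $E|X_j-X_{j-1}|_D^2\le e(\tau_{j-1})$. The product in (7) is therefore at most $\sigma\kappa\sqrt{\tau_1}=\kappa^2$ when $j=1$, and at most $\kappa^2(\tau_j/\tau_{j-1})^{1/2}=2\kappa^2$ when $j>1$. Finally, $e(\tau_J)\le\sigma/2^{J-1}\le\sigma/T$.

Q. E. D.

### 3.2. The Bound on Minimax Regret

*Proposition 1*: For every treatment set and every $T\ge C_0d^2$,

$$V\le4V_0+C(\ln T)^{5/2}\big(V_0\cdot d\sqrt T\big)^{1/2}. \tag{8}$$

Consequently,

$$V\le C\,d^{1/4}(\ln T)^{5/2}\,V_0. \tag{9}$$

□

Proof: By Lemma 1, we may fix a finitely supported prior and suppose that outcomes are binary. Let $X$ be a best treatment for the realized sequence $(\theta_t)$. Define $x_t\equiv E(X|F_{t-1})$ and $\bar\theta_t\equiv E(\theta_t|F_{t-1})$.

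The planner will use a design with mean near $x_t$. The difficulty is that the available designs change as $x_t$ moves. Part I records the resulting losses of precision in an increasing sequence of matrices. Part II groups the increments, Part III bounds the regret due to one group, and Part IV sums.

*I:* Set $Q_0\equiv M_0^{-1}$. At date $t$, let $D_t$ minimize

$$\sigma(x_t,D)-\ln\det(Q_{t-1}+D)$$

over $D\succeq0$, and set $Q_t\equiv Q_{t-1}+D_t$. A minimizer exists because (4) gives $\sigma(x_t,D)\ge\operatorname{tr}(DM_0)/T$.

The objective is convex. The subgradients of $\sigma(x_t,\cdot)$ are the matrices $M(\lambda)$ that attain the maximum in (3). Hence, the optimality conditions provide a design $\lambda_t$, with $M_t\equiv M(\lambda_t)$, such that

$$\|x(\lambda_t)-x_t\|\le\gamma,\qquad M_t\succeq Q_t^{-1},\qquad\sigma(x_t,D_t)=\operatorname{tr}(D_tQ_t^{-1}). \tag{10}$$

The planner draws $a_t$ from $\lambda_t$. Note that $D_t$, $Q_t$, and $\lambda_t$ are functions of $F_{t-1}$.

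The trace in (10) is at most $d$, so $\operatorname{tr}(D_tM_0)\le dT$ and $\operatorname{tr}(Q_TM_0)\le d(1+T^2)$. By concavity of $\ln\det$, the trace in (10) is also at most $\ln\det Q_t-\ln\det Q_{t-1}$. It follows that

$$\sum_t\sigma(x_t,D_t)\le\ln\det(Q_TM_0)\le d\ln(1+T^2). \tag{11}$$

Given $F_{t-1}$, treatment $a_t$ is independent of the state. Hence, Bayes regret equals

$$E\sum_t[x_t-x(\lambda_t)]\cdot\bar\theta_t+E\sum_tX\cdot(\theta_t-\bar\theta_t)\ \le\ 4\bar V+E\sum_tX\cdot(\theta_t-\bar\theta_t). \tag{12}$$

*II:* We use the dyadic decomposition of partial sums, as in Dwork *et al.* (2010). For $u=1,\dots,T$, let $b(u)$ be the largest power of two that divides $u$. Define

$$B_u\equiv\sum_{u-b(u)<i\le u}D_i,\qquad T_u\equiv\{t\le T:\ u\le t<u+b(u)\}.$$

Also set $B_0\equiv Q_0$, $T_0\equiv\{1,\dots,T\}$, and $x_0\equiv x_1$, and let $F_{-1}$ be the empty history. The binary expansion of $t$ shows that $Q_t=\sum_{u:\,t\in T_u}B_u$. The last term of (12) is therefore $\sum_u\Gamma_u$, where

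$$\Gamma_u\equiv E\sum_{t\in T_u}(Q_t^{-1}B_uX)\cdot(\theta_t-\bar\theta_t).$$

The sequence $(x_t)$ is a martingale, and $D_i$ is a function of $F_{i-1}$. Sublinearity and concavity of $\sigma$ imply that, for $u\ge1$,

$$E\sigma(x_u,B_u)\le\sum_{u-b(u)<i\le u}E\sigma(x_u,D_i)\le\sum_{u-b(u)<i\le u}E\sigma(x_i,D_i). \tag{13}$$

*III:* Fix $u$. In this part, expectations and mutual informations are conditional on the realized history $F_{u-1}$ until the final step. Write $\sigma\equiv\sigma(x_u,B_u)$. Apply Lemma 4 to the conditional distribution of $X$, with $D=B_u$ and with noise independent of the trial. Decompose

$$X=x_u+\sum_{j=1}^J(X_j-X_{j-1})+(X-X_J).$$

The term $x_u$ contributes zero to $\Gamma_u$. For $t\in T_u$ we have $B_u\preceq Q_t$, and so $B_uQ_t^{-1}B_u\preceq B_u$. This and (10) show that, for all vectors $z$ and $\zeta$,

$$|(Q_t^{-1}B_uz)\cdot\zeta|\le|z|_{B_u}\,|\zeta|_{M_t}. \tag{14}$$

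Given that $|\theta_t-\bar\theta_t|_{M_t}\le2$, the term $X-X_J$ contributes at most $2|T_u|(\sigma/T)^{1/2}\le2(|T_u|\sigma)^{1/2}$.

The term $X_j-X_{j-1}$ is a function of $U_j$. In its contribution we may therefore replace $\theta_t-\bar\theta_t$ by

$$\zeta_t\equiv E(\theta_t|F_{t-1},U_j)-\bar\theta_t .$$

We now use the information argument of Russo and Van Roy (2016). Dong and Van Roy (2018) applied it to an approximation of the best treatment, and Gouverneur *et al.* (2024) to a chain of approximations. Given $F_{t-1}$, treatment $a_t$ is independent of $(\theta_t,U_j)$. Learning $U_j$ thus changes the conditional mean of $y_t$ by $a_t\cdot\zeta_t$. Pinsker's inequality gives

$$E|\zeta_t|_{M_t}^2=E(a_t\cdot\zeta_t)^2\le2I(U_j;a_t,y_t\,|\,F_{t-1}).$$

Sum over the consecutive dates in $T_u$. Given $X$, the observation $U_j$ is independent of the trial. The chain rule and the data processing inequality yield

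$$\sum_{t\in T_u}E|\zeta_t|_{M_t}^2\le2I(X;U_j).$$

By (14), the Cauchy–Schwarz inequality, and (7), the term $X_j-X_{j-1}$ contributes at most $2(\ell\,|T_u|\,\sigma)^{1/2}$. Adding the contributions and averaging over $F_{u-1}$ gives

$$\Gamma_u\le2(J\sqrt\ell+1)\,\big[\,|T_u|\,E\sigma(x_u,B_u)\big]^{1/2}. \tag{15}$$

*IV:* Consider the indices $u\ge1$ that share one value of $b(u)$. Their sets $T_u$ are disjoint, and so are their ranges of summation in (13). By (11), (13), and the Cauchy–Schwarz inequality, the sum of $[\,|T_u|\,E\sigma(x_u,B_u)]^{1/2}$ over these indices is at most $[Td\ln(1+T^2)]^{1/2}$.

There are at most $J$ values of $b(u)$. For $u=0$, the choice of $M_0$ gives $\sigma(x_0,B_0)\le d$. Hence, Bayes regret is at most

$$4\bar V+2(J\sqrt\ell+1)(J+1)\big[Td\ln(1+T^2)\big]^{1/2}.$$

Given that $\ell T=18\bar V\sqrt T$, this proves (8). Lemma 2 gives $d\sqrt T\le100\sqrt d\,V_0$, which yields (9).

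Q. E. D.

## 4. Treatment Sets That Attain the Bound

### 4.1. The Construction

Fix integers $m\ge1$ and $N\ge2$. Let

$$d=N(m+1)+1,\qquad h\equiv d^4,\qquad L\equiv12Nh,\qquad\rho_i\equiv3(N-i).$$

A treatment consists of an intercept equal to 1, followed by $N$ blocks in $\mathbb R^m\times\mathbb R$. One may think of a block as $m$ doses and the quantity of a resource that they consume. Let $e_{jk}$ be the unit vector for dose $k$ of block $j$, and let $f_j$ be the unit vector for resource $j$. Define

$$K\equiv\{(x,|x|^2):\ x\in[-m^{-1/2},m^{-1/2}]^m\},\qquad E_i\equiv\{\pm he_{jk},\ Lf_j:\ j>i,\ k\le m\}.$$

The set $A(m,N)$ contains treatments of $N$ levels.

- A treatment of *level* $N$ has each of its blocks in $K$.
- A treatment of *level* $i<N$ is formed by choosing blocks $1,\dots,i$ in $K$, setting the later blocks to zero, and adding the vector $Lf_i+\rho_iv$ for some $v\in E_i$.

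A treatment of level $i<N$ spends resource $i$ to obtain a magnified view of one coordinate in a later block. Block $j$ is therefore hard to learn only if all earlier resources are more costly than its own. In a stationary state, this can be true of only logarithmically many blocks. A time trend can make it true of every block in turn.

### 4.2. Regret with Time Trends

*Proposition 2*: Let $A=A(m,N)$ and $T\ge d^{27}$. For every rule, there is a noiseless state in which regret is at least $m\sqrt{NT}/120$. □

Proof: Part I defines a prior on noiseless states. Parts II and III apply Assouad's method within each of $N$ stages. The devices of randomizing an intercept and of making informative treatments costly appear in Shamir (2015). As we bound Bayes regret, we may suppose that the rule is deterministic.

*I:* Let $n\equiv\lfloor T/N\rfloor$, $\varepsilon\equiv m/(20\sqrt n)$, and $p\equiv1/(10NL)$. Then $\sqrt n\ge d^{13}$ and $\varepsilon\le p$. Draw $\omega_1,\dots,\omega_N$ independently and uniformly from $\{\pm m^{-1/2}\}^m$. Draw $\eta_1,\dots,\eta_T$ independently from the density $\phi(y)=2\cos^2(\pi y)$ on $[-\frac12,\frac12]$.

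Divide the subjects into $N$ stages of length $n$, and set $\theta_t=0$ for any who remain. In stage $j$, the vector $\theta_t$ has intercept $\eta_t$. Its block $i$ is $(2p\omega_i,-p)$ if $i<j$, is $(\varepsilon\omega_j,0)$ if $i=j$, and is zero if $i>j$. For every treatment,

$$|a\cdot\theta_t-\eta_t|\le3Np+pL+3NpL\le\tfrac12 .$$

Thus, $\theta_t\in\Theta$.

We measure losses relative to the treatment with blocks $(\omega_i,1)$, $i=1,\dots,N$. In stage $j$ its outcome is $\eta_t+(j-1)p+\varepsilon$. A point $(x,|x|^2)$ in block $i<j$ contributes $p(1-|x-\omega_i|^2)\le p$. Hence, a treatment of level at least $j$ whose doses in block $j$ are $x$ loses at least $\varepsilon(1-x\cdot\omega_j)\ge0$.

Call a treatment *costly* if its level is below $j$. Its outcome is at most $\eta_t+(j-1)p-pL+6Nph$. It therefore loses at least $\varepsilon+pL/2=\varepsilon+1/(20N)$.

*II:* Fix stage $j$. Condition on the earlier history and on $\omega_1,\dots,\omega_{j-1}$, all of which are independent of $\omega_j$. Let $\beta\equiv\lceil20N\varepsilon n\rceil\le2Nm\sqrt n$. Modify the rule so that, once it has made $\beta$ costly assignments in this stage, it assigns the treatment whose blocks are all zero.

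Under the modified rule, let $w_t$ be the doses in block $j$ if $a_t$ is not costly, and let $w_t=0$ otherwise. Define

$$Z\equiv\varepsilon\sum_{t\text{ in stage }j}(1-w_t\cdot\omega_j)\ \in\ [0,2\varepsilon n].$$

If the original rule makes fewer than $\beta$ costly assignments, the two rules coincide and its loss is at least $Z$. Otherwise, its loss is at least $\beta/(20N)\ge\varepsilon n$. In both cases the original rule loses at least $Z/2$.

*III:* Compare two values of $\omega_j$ that differ only in coordinate $k$. Given the history, the two densities of $y_t$ are translates of $\phi$. The distance $r_t$ between them is at most $6\varepsilon Nh/\sqrt m$ if $a_t$ is costly, and at most $2\varepsilon/m$ otherwise. Along every history of the modified rule,

$$\sum_tr_t^2\le\frac{4n\varepsilon^2}{m^2}+\frac{36\beta\varepsilon^2N^2h^2}{m}\le0.01+\frac{0.18\,d^{11}}{\sqrt n}\le0.02 .$$

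The derivative of $\sqrt\phi$ has squared $L^2$ norm $\pi^2$. Hence, translates at distance $r$ have Hellinger affinity at least $1-\pi^2r^2/2$. Backward induction on $t$, using $(1-u)(1-v)\ge1-u-v$ and the bound along every history, shows that the two distributions of the stage history have affinity at least $1-0.01\pi^2$. Their total variation distance is then at most $\pi\sqrt{0.02}<\frac12$.

Given that $|w_{tk}|\le m^{-1/2}$, it follows that $E(w_{tk}\omega_{jk})\le1/(2m)$ for each $k$. Hence, $EZ\ge\varepsilon n/2$. The expected loss over all stages is at least $N\varepsilon n/4=Nm\sqrt n/80\ge m\sqrt{NT}/120$.

Q. E. D.

### 4.3. Regret in Stationary States

*Proposition 3*: Let $A=A(m,N)$ and $T\ge d^4$. Then $V_0\le C(m+\sqrt d)\sqrt T\,\ln T$. □

Proof: The rule works in phases. Each phase uses a design that balances information against estimated regret, as in Wagenmaker, Katz-Samuels, and Jamieson (2021). Parts I through IV analyze one phase, and Part V combines the phases. We may suppose that outcomes are binary. Let $\theta$ be the true parameter.

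For a vector $\varphi$, define the gap $\Delta_\varphi(a)\equiv\max_{b\in A}b\cdot\varphi-a\cdot\varphi$. A phase starts from an estimate $\varphi$ with $\max_a\Delta_\varphi(a)\le4$ and a tolerance $\varepsilon\in[T^{-1/2},2]$. In Parts I through IV, write $\Delta\equiv\Delta_\varphi$ and $w(a)\equiv1+\Delta(a)/\varepsilon$.

*I:* Let $\pi_j\equiv-f_j\cdot\varphi$ be the estimated price of resource $j$, and let $q_j\equiv\max(\pi_j,0)+\varepsilon$. Comparing the values $(0,0)$ and $(\pm x,1)$ of block $j$, where $x$ is a corner of the cube, shows that $\pi_j\le4$. Hence, $\varepsilon\le q_j\le6$.

Call block $j$ *easy* if $\pi_i\le2q_j$ for some $i<j$, and call it *hard* otherwise. If $i<j$ and $j$ is hard, then $q_i>2q_j$. There are therefore at most $1+\log_2(6/\varepsilon)$ hard blocks. Their coordinates span a subspace $H$ of dimension $r\le Cm\ln T$.

*II:* For a pair of treatments, let $w(a,b)\equiv\max[w(a),w(b)]$. Apply the Kiefer–Wolfowitz theorem to the vectors $(a-b)/w(a,b)^{1/2}$, within their span. This yields a distribution $\nu$ on pairs such that, for all $a$, $b$, and $\psi\in\mathbb R^d$,

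$$\frac{[(a-b)\cdot\psi]^2}{w(a,b)}\le d\,E_\nu\frac{[(\tilde a-\tilde b)\cdot\psi]^2}{w(\tilde a,\tilde b)}\le2d\,E_\nu\frac{(\tilde a\cdot\psi)^2+(\tilde b\cdot\psi)^2}{w(\tilde a,\tilde b)} .$$

Give each member of the pair $(\tilde a,\tilde b)$ the mass $\nu(\tilde a,\tilde b)/[2w(\tilde a,\tilde b)]$, and put the remaining mass on a treatment with zero gap. The resulting design has mean gap at most $\varepsilon$.

Repeat the construction using only pairs with $a-b\in H$, and let $\lambda$ be the average of the two designs. Then $E_\lambda\Delta\le\varepsilon$, and $\lambda$ has at most $3d^2$ support points.

Given $n>0$, assign $\lceil n\lambda(a)\rceil$ subjects to each support point. Also assign one subject to each member of a basis contained in $A$. Let $S\equiv\sum a_ta_t'$ over these subjects, and define $\|y\|_*^2\equiv n\,y'S^{-1}y$. Given that $S\succeq nM(\lambda)$,

$$\|a-b\|_*^2\le8d\,w(a,b)\ \text{ for all pairs},\qquad\|a-b\|_*^2\le8r\,w(a,b)\ \text{ if }a-b\in H. \tag{16}$$

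*III:* For each block $j$, choose a point $u_j^*\in K$ that is best under $\varphi$. Given a treatment $a$, let $\bar a$ be obtained by replacing each of its choices from $K$ by $u_j^*$, keeping its level and added vector. There are at most $2d^2$ treatments of the form $\bar a$. One of them, say $a^\circ$, has zero gap. Write

$$a-a^\circ=(\bar a-a^\circ)+y_H+\sum_{j\text{ easy}}y_j, \tag{17}$$

where $y_H$ and $y_j$ are the parts of $a-\bar a$ in $H$ and in block $j$. Both $\bar a$ and $\bar a+y_H$ are treatments with gap at most $\Delta(a)$. Hence, (16) gives

$$\|\bar a-a^\circ\|_*^2\le8d\,w(a),\qquad\|y_H\|_*^2\le8r\,w(a). \tag{18}$$

We next show that

$$\Big\|\sum_{j\text{ easy}}y_j\Big\|_*^2\le C\,w(a). \tag{19}$$

Fix an easy block $j$ with $y_j\ne0$, and choose $i<j$ with $\pi_i\le2q_j$. The level of $a$ is at least $j$, so it exceeds $i$. Let $\kappa\equiv\max_{v\in E_i}v\cdot\varphi\ge0$. Let $P$ be the value under $\varphi$ of the intercept together with $u_1^*,\dots,u_i^*$.

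The part of $a$ beyond block $i$ is a nonnegative combination of members of $E_i$. Its choices from $K$ require total weight at most $N(\sqrt m+1)/h\le1$. Its added vector, if it has one, requires weight at most $1+(\rho_i-3)$. It follows that

$$a\cdot\varphi\le P+(\rho_i-1)\kappa .$$

Let $b_v$ be the treatment of level $i$ built from $u_1^*,\dots,u_i^*$ and $v\in E_i$. Its value is $P-L\pi_i+\rho_i\,v\cdot\varphi$. Therefore,

$$\Delta(b_v)\le\Delta(a)+L\pi_i+(\rho_i-1)\kappa-\rho_i\,v\cdot\varphi. \tag{20}$$

Gaps are nonnegative, so taking $v$ to attain $\kappa$ shows that $\kappa\le\Delta(a)+L\pi_i$. For $v$ in block $j$, we have $-v\cdot\varphi\le\max(\kappa,Lq_j)$. Inserting these two facts in (20) gives $\Delta(b_v)\le\rho_i[2\Delta(a)+5Lq_j]$. Thus, for all such $v$,

$$w(b_v)\le\rho_i[2w(a)+5Lq_j/\varepsilon].$$

Let $b_+$, $b_-$, and $b_f$ correspond to $v=he_{jk}$, $-he_{jk}$, and $Lf_j$. Then

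$$e_{jk}=\frac{b_+-b_-}{2\rho_ih},\qquad f_j=\frac{(b_f-b_+)+(b_f-b_-)}{2\rho_iL}.$$

By (16), every coordinate vector $e$ of block $j$ satisfies $\|e\|_*^2\le8d\,[2w(a)+5Lq_j/\varepsilon]/h^2$.

Let $x$ and $x^*$ be the doses of $a$ and $\bar a$ in block $j$. Both have norm at most 1, so $|y_j|^2\le5|x-x^*|^2\le20$. If $\pi_j>0$, the value of block $j$ is a strongly concave function of the doses, maximized over the cube at $x^*$. Hence, $\pi_j|x-x^*|^2\le\Delta(a)$. Whatever the sign of $\pi_j$, it follows that $q_j|y_j|^2/\varepsilon\le20\,w(a)$. Expanding $y_j$ in its $m+1$ coordinates now yields

$$\|y_j\|_*^2\le\frac{8d(m+1)(40+100L)}{h^2}\,w(a)\le\frac{C\,w(a)}{d^2}.$$

There are fewer than $d$ blocks, so (19) follows.

*IV:* Let $\varphi^+$ be the least squares estimate from this phase, and let $\xi\equiv S^{1/2}(\varphi^+-\theta)$. Hoeffding (1963) shows that a mean-zero variable $\eta$ with range of length 2 satisfies $Ee^{z\eta}\le e^{z^2/2}$. By independence, $Ee^{v\cdot\xi}\le e^{|v|^2/2}$ for all $v$.

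Take a fixed subspace of dimension $k$ and a $\frac12$-net of its unit sphere with at most $5^k$ points. A union bound shows that the projection of $\xi$ on the subspace has norm at most $C(k+\ln T)^{1/2}$, except with probability $T^{-3}$. Apply this to each of the lines spanned by $S^{-1/2}(\bar a-a^\circ)$, to $S^{-1/2}H$, and to $\mathbb R^d$.

For any $y$, we have $\sqrt n\,y\cdot(\varphi^+-\theta)=(\sqrt n\,S^{-1/2}y)\cdot\xi$, and the vector in parentheses has length $\|y\|_*$. By (17)–(19), with probability at least $1-T^{-2}$,

$$|(a-a^\circ)\cdot(\varphi^+-\theta)|\le W\,[w(a)/n]^{1/2}\quad\text{for all }a\in A, \tag{21}$$

where $W\equiv C_1(m+\sqrt d)\ln T$ and $C_1\ge1$ is an absolute constant.

*V:* Call $\varphi$ *$\varepsilon$-accurate* if $|\Delta_\varphi(a)-\Delta_\theta(a)|\le[\varepsilon+\Delta_\theta(a)]/2$ for all $a$. Given that $\Delta_\theta\le2$ and $\varepsilon\le2$, accuracy implies that $\Delta_\varphi\le4$ and $\Delta_\theta\le\varepsilon+2\Delta_\varphi$.

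Start from $\varphi=0$, which is 2-accurate, and $\varepsilon=2$. Run a phase with $n=(12W/\varepsilon)^2$, replace $(\varphi,\varepsilon)$ by $(\varphi^+,\varepsilon/2)$, and continue until the subjects are exhausted. If the condition $\Delta_\varphi\le4$ ever fails, assign the remaining treatments arbitrarily. We may suppose that $36W^2\le T$, because regret never exceeds $2T$. Every phase that begins then has $n\le4T$, and hence $\varepsilon\ge T^{-1/2}$.

Suppose that $\varphi$ is $\varepsilon$-accurate and that (21) holds. The error $g(a)\equiv(a-a^\circ)\cdot(\varphi^+-\theta)$ then satisfies

$$|g(a)|\le[\varepsilon+\Delta_\varphi(a)]/12\le[\varepsilon+\Delta_\theta(a)]/8 .$$

Moreover,

$$\Delta_{\varphi^+}(a)-\Delta_\theta(a)=\max_b[g(b)-\Delta_\theta(b)]-g(a),$$

and the maximum lies in $[-\varepsilon/8,\varepsilon/8]$. Thus, $\varphi^+$ is $(\varepsilon/2)$-accurate.

A phase that starts from an accurate estimate incurs regret at most $3n\varepsilon+8d^2=36W\sqrt n+8d^2$. The values of $\sqrt n$ double from phase to phase, and there are at most $C\ln T$ phases. Failures of (21) add at most $C$ to expected regret. Total regret is therefore at most $CW\sqrt T+Cd^2\ln T$, which is at most $CW\sqrt T$ when $T\ge d^4$.

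Q. E. D.

### 4.4. Implications of the Bounds

Let $2\le N\le m$ and $T\ge d^{27}$. Then $d\le3mN$ and $\sqrt d\le2m$. Propositions 2 and 3 give

$$V\ge c\sqrt{mdT},\qquad V_0\le Cm\sqrt T\ln T .$$

Inserting the first inequality in (8) shows that $V_0\ge cm\sqrt T/(\ln T)^5$. Inserting the second shows that $V\le C\sqrt{mdT}(\ln T)^3$. Both minimax regrets on $A(m,N)$ are thus determined up to logarithms. As $N$ falls from $m$ to 2, the order of $V_0$ rises from $\sqrt{dT}$ to $d\sqrt T$. Bound (8) is therefore attained over the whole range of possible orders of $V_0$.

Taking $N=m$ gives the largest price. For every $d=m^2+m+1$ with $m\ge2$, and every $T\ge d^{27}$,

$$\frac{c\,d^{1/4}}{\ln T}\ \le\ \sup_A\frac{V}{V_0}\ \le\ C\,d^{1/4}(\ln T)^{5/2}. \tag{22}$$

When $T$ is polynomial in $d$, the two sides differ only by powers of $\ln d$. Table 1 places the new examples beside the known ones.

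Table 1: Orders of Minimax Regret, Omitting Powers of $\ln T$

| Treatment set | Stationary, $V_0$ | With trends, $V$ | Ratio |
|---|---|---|---|
| $d$ unrelated treatments (known) | $\sqrt{dT}$ | $\sqrt{dT}$ | 1 |
| Cube (known) | $d\sqrt T$ | $d\sqrt T$ | 1 |
| $A(m,N)$, $N\le m$ | $m\sqrt T$ | $\sqrt{mdT}$ | $\sqrt{d/m}$ |
| $A(m,m)$ | $\sqrt{dT}$ | $d^{3/4}\sqrt T$ | $d^{1/4}$ |

The findings can be restated in terms of sample size. Suppose the planner wants regret per subject to be at most a sufficiently small $\varepsilon$, and ignore logarithms. On $A(m,m)$, the required number of subjects has order $d/\varepsilon^2$ under stationarity and $d^{3/2}/\varepsilon^2$ under arbitrary trends. No treatment set has a larger proportional increase.

## 5. Conclusion

The familiar linear bandit problems suggest that protection against time trends is nearly free. We have shown that it can multiply minimax regret by $d^{1/4}$, and that it cannot do more, up to logarithms. The trend that attains this price is fixed before the trial begins, and its distribution is constant within each of about $\sqrt d$ stages.

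Several questions remain. We have not determined the powers of $\ln T$ in (22). Nor have we tried to minimize the sample size $d^{27}$ in Proposition 2. The upper bound holds once $T$ has order $d^2$, and it would be useful to know whether the full price can arise that early.

Proposition 1 establishes existence of a rule through the minimax theorem. It does not provide an efficient procedure that converts a good stationary rule into one that is robust to trends.

Finally, our stationary benchmark permits arbitrary bounded noise in outcomes, as is usual in the stochastic model. One may instead require that $y_t=a_t\cdot\theta_t$, with the $\theta_t$ independent and identically distributed on $\Theta$. Such states are stationary in our sense, so the separation in Section 4 holds for this narrower benchmark as well. Our proof of the upper bound uses outcome noise, and we make no claim about the largest price relative to the narrower benchmark.
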